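\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\M}{\mathfrak M}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\st}{st}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\title{Quadratic Rado's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterise the nondegenerate quadratic forms $Q$ in at least six variables, and the generic ones in five variables, for which every finite colouring of $\N$ has a monochromatic solution to $Q=0$. They are the forms that vanish, over $\R$ and over every $\Q_p$, at a tuple of power series whose lowest coefficients all equal $1$. For these forms a positive proportion of all solutions is monochromatic. For non-diagonal forms we also show that, with any number of colours, the least number of monochromatic solutions is asymptotically attained by colourings that depend only on size and residue class.
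\end{abstract}

\maketitle

\section{Introduction}

An equation is called \emph{Ramsey}, or partition regular, if every finite colouring of $\N$ admits a solution whose coordinates all have the same colour. The subject begins with Schur's theorem~\cite{Sch} that $x+y=z$ is Ramsey. Its linear part was completed by Rado~\cite{Rad}: an equation $a_1x_1+\dots+a_sx_s=0$ with non-zero coefficients is Ramsey exactly when some of the coefficients sum to zero. A central problem is to find such a criterion for non-linear equations. For homogeneous polynomials it is posed in~\cite[Question~2]{LB}.

This paper treats degree two. Chow, Lindqvist and Prendiville~\cite{CLP} proved that Rado's criterion remains valid for \emph{diagonal} quadratic forms in at least five variables. For a general form $Q$, Rado's condition says that $Q(\one_I)=0$ for some non-empty $I\subseteq[s]:=\{1,\dots,s\}$, where $\one_I$ is the indicator vector of $I$. This condition is always necessary~\cite{LB,DL}. Cross terms, however, create further obstructions.

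\medskip

\noindent\emph{Example 1.} For positive integers $b_3,\dots,b_6$ with sum less than $1000$, consider the nondegenerate form
\[
Q_b=(x_1-x_2)^2-x_1(b_3x_3+\dots+b_6x_6)+1000(x_3^2+\dots+x_6^2).
\]
It satisfies Rado's condition with $I=\{1,2\}$, and with no other $I$. Take $b=(5,5,5,5)$, and colour $5^kn$, where $5\nmid n$, by $k \bmod 6$ and $n\bmod 5^6$. Divide a monochromatic zero by a coordinate of least $5$-adic valuation. The result is congruent to some $\one_I$ modulo $5^6$, which forces $I=\{1,2\}$. The equation now gives $(x_1-x_2)^2$ an odd valuation, which is impossible.

\medskip

Liu, Pach and S\'andor~\cite{LPS} showed that divisibility is the only obstruction to monochromatic solutions of $x+y=p(z)$ with two colours. We show that divisibility and size are the only obstructions for quadratic forms, and we determine when they occur.

\subsection{Main results}
Throughout, $Q\in\Z[x_1,\dots,x_s]$ is a nondegenerate quadratic form. A \emph{monic zero} of $Q$ over a field is a tuple of formal power series over that field of the shape
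\[
x_i(t)=t^{k_i}+(\text{terms of higher degree}),\qquad Q(x_1(t),\dots,x_s(t))=0.
\]
A form in five variables is \emph{generic} if there are $i\ne j$ such that one of $x_i^2,x_ix_j,x_j^2$ occurs in $Q$, and the equations
\[
x_i=x_j=\partial_iQ(x)=\partial_jQ(x)=Q(x)=0
\]
have no non-zero complex solution. This is a Zariski open condition, satisfied for instance by $x_1^2+x_1x_3+x_2x_4+x_5^2$.

\begin{theorem}\label{thm-char}
Let $s\ge6$, or let $s=5$ and $Q$ be generic. The following are equivalent.
\begin{enumerate}
\item[(i)] The equation $Q=0$ is Ramsey.
\item[(ii)] $Q$ has a monic zero over $\R$ and over $\Q_p$ for every prime $p$.
\item[(iii)] For every $r$ there is $c>0$ such that, for all large $N$, every $r$-colouring of $[N]$ has at least $cN^{s-2}$ monochromatic solutions to $Q=0$.
\end{enumerate}
\end{theorem}

There are only $O(N^{s-2})$ solutions in $[N]^s$, so the order in (iii) is best possible. For most forms the criterion reduces to Rado's.

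\begin{corollary}\label{cor-minors}
Let $Q$ be as in Theorem~\ref{thm-char}, and suppose that no principal minor of its matrix vanishes. Then $Q=0$ is Ramsey if and only if $Q(\one_I)=0$ for some non-empty $I\subseteq[s]$.
\end{corollary}

\begin{proof}
A monic zero gives $Q(\one_I)=0$, where $I$ is the set of indices with $k_i$ minimal. Conversely, if $Q(\one_I)=0$, then the hypothesis gives $i\in I$ with $\partial_iQ(\one_I)\ne0$. Put $x_j=1$ for $j\in I\setminus\{i\}$ and $x_j=t$ for $j\notin I$, and solve for $x_i\in1+t\Q[[t]]$.
\end{proof}

In general, different primes need different monic zeros.

\medskip

\noindent\emph{Example 2.} In a monic zero of $Q_b$, the exponents $k_1=k_2$ are smaller than the others. Comparing lowest terms, we see that $Q_b$ has a monic zero over a field of characteristic zero exactly when some non-empty subsum of $b_3,\dots,b_6$ is a square in that field. Take $b=(2,13,17,221)$. No subsum is a square in $\Q$, but one of $13$, $17$ and $221=13\cdot17$ is a square in each $\Q_p$. So $Q_b=0$ is Ramsey, although $Q_b$ has no monic zero over $\Q$.

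\medskip

Our second result describes the best colourings with a given number of colours. Let $M_r(N)$ be the least number of monochromatic solutions to $Q=0$ in an $r$-colouring of $[N]$.

\begin{theorem}\label{thm-optimal}
Let $Q$ be as in Theorem~\ref{thm-char} and non-diagonal, and let $r\in\N$. Then $M_r(N)/N^{s-2}$ converges. For every $\varepsilon>0$ there is $m$ such that, for all large $N$, some $r$-colouring of $[N]$ in which the colour of $x$ depends only on $x\bmod m$ and $\lceil mx/N\rceil$ has at most $M_r(N)+\varepsilon N^{s-2}$ monochromatic solutions.
\end{theorem}

\subsection{Remark}
The proof in~\cite{CLP} transfers the problem to a linear equation in the squares $x_i^2$, so it needs a diagonal form. With cross terms, the exponential sum over a colour class no longer factorises, and existing methods for restricted variables need more of them. Translation invariant forms in dense sets were treated by Keil~\cite{Kei}, by Zhao~\cite{Zha} in nine variables, and under a genericity condition in eight variables in~\cite{PTZZ}. For prime variables, Green~\cite{Gre} handled generic forms in eight variables, and a recent preprint~\cite{Seven} reaches seven.

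We apply the circle method only after eliminating most of the unknown functions by means of reflections of the quadric. This step is modelled on the orthogonality criterion of Daboussi and K\'atai~\cite{Kat}, which Frantzikinakis and Host~\cite{FH} brought into Ramsey theory. That criterion concerns multiplicative functions. Here the functions are arbitrary, and the symmetry comes from the equation.

\subsection{Other related work}
The theorem of~\cite{LPS} extends the result of Green and Lindqvist~\cite{GL} on $x+y=z^2$. Necessary conditions for general polynomials, obtained from real and $p$-adic colourings, are due to Di Nasso and Luperi Baglini~\cite{DL} and to Barrett, Lupini and Moreira~\cite{BLM}. Our condition (ii) is in the same spirit, but it also records cancellation among the leading monomials. Bounds of the type (iii) were proved for linear systems by Frankl, Graham and R\"odl~\cite{FGR}, and for diagonal equations by Prendiville~\cite{Pre} and by Chapman and Chow~\cite{CC}. For ternary forms, see~\cite{FH,FKM,Len}.

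\medskip

\noindent\textbf{Organisation.} Section~\ref{sec-overview} outlines the argument. Section~\ref{sec-count} proves the counting result on which both theorems rest, and Section~\ref{sec-char} deduces them. Section~\ref{sec-remarks} discusses decidability and the cases left open.

\section{Overview of the methods}\label{sec-overview}

We first show that, for a non-diagonal form, the sum $\sum_{Q(x)=0}f_1(x_1)\cdots f_s(x_s)$ depends asymptotically only on the averages of the bounded functions $f_i$ over intervals and residue classes. A reflection in a vector of the $(x_1,x_2)$-plane preserves $Q$ and fixes $x_3,\dots,x_s$. Any one such reflection keeps only a fraction of the integer zeros integral. Still, a typical zero is kept integral, and of comparable size, by many of them (Lemma~\ref{lem-returns}). The Cauchy--Schwarz inequality therefore removes $f_3,\dots,f_s$, at the price of doubling $f_1$ and $f_2$.

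Four functions of linear forms remain. If these forms are independent, a second family of reflections fixes three of them, and only two functions survive. Three variables are then unweighted, which is enough for the circle method (Lemma~\ref{lem-proj}). If the four forms satisfy a linear relation, we use Fourier analysis instead.

This reduces the Ramsey problem to one about measurable colourings of $(0,1]\times\prod_p\Z_p$. Averaging over dilations, we may suppose that the colour densities are nearly constant on most small cells. Monic zeros at finitely many places give a multiplicative pattern of cells that carries solutions, and so do all its powers. Gallai's theorem finds such a power in one colour. For the converse, we colour by characters of $\Q_p^\times$ and pass to a limit of monochromatic solutions on a compactification of the quadric.

\section{Counting zeros with arbitrary weights}\label{sec-count}

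In this section $Q$ is indefinite and $s\ge5$. We write $B(x,y)=Q(x+y)-Q(x)-Q(y)$ and take orthogonal complements with respect to $B$. The standard basis is $\be_1,\dots,\be_s$, so that $\partial_iQ(x)=B(x,\be_i)$. We put $e(\alpha)=\exp(2\pi i\alpha)$ and $\Q_\infty=\R$, and $\|\cdot\|$ is the distance to the nearest integer point.

\subsection{Local and balanced functions}
Let $\Zh=\prod_p\Z_p$, let $\A_f=\Q\otimes\Zh$, and let $\A=\R\times\A_f$ carry the Haar measure in which $[0,1]\times\Zh$ has mass $1$. The map $\iota_N(x)=(x/N,x)$ from $\Q$ to $\A$ records size and residues. Let $X=\{\xi\in\A^s:Q(\xi)=0\}$, with the measure $\mu=\prod_{p\le\infty}\mu_p$, where $\mu_p$ is the usual density measure $|dx/dQ|_p$ on the zeros in $\Q_p^s$. The classical Hardy--Littlewood asymptotic formula with congruence conditions (see~\cite{Bir,HB}) states that
\begin{equation}\label{eq-HL}
N^{2-s}\sum_{x\in\Q^s,\ Q(x)=0}\phi(\iota_Nx)\longrightarrow\int_X\phi\,d\mu\qquad\text{for all }\phi\in C_c(\A^s).
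\end{equation}

Let $N_j\to\infty$. For uniformly bounded functions $f_j$ on $\Q$ and $u\in L^\infty(\A)$, write $f_j\rightharpoonup u$ if $N_j^{-1}\sum_{x\in\Q}f_j(x)\phi(\iota_{N_j}x)\to\int u\phi$ for all $\phi\in C_c(\A)$. Every uniformly bounded sequence has a subsequence with such a limit.

\begin{theorem}\label{thm-count}
Let $Q$ be as in Theorem~\ref{thm-char} and non-diagonal. The coordinate maps $X\to\A$ pull null sets back to null sets. If $f_{i,j}\rightharpoonup u_i$ for each $i\in[s]$, then for all $\phi\in C_c(\A^s)$,
\[
N_j^{2-s}\sum_{x\in\Q^s,\ Q(x)=0}\phi(\iota_{N_j}x)\prod_{i=1}^sf_{i,j}(x_i)\longrightarrow\int_X\phi(\xi)\prod_{i=1}^su_i(\xi_i)\,d\mu(\xi).
\]
\end{theorem}

It suffices to prove convergence along every non-principal ultrafilter. Fix one, and let $N$ be the nonstandard integer defined by $(N_j)$. Consider the $\Q$-vector space $G$ and the set $\Omega$ given by
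\[
G=\bigcup_{D\in\N}\{x\in D^{-1}\,{}^*\Z:|x|\le DN\},\qquad\Omega=\{x\in G^s:Q(x)=0\}.
\]
We give $G^d$ and $\Omega$ the $\sigma$-finite Loeb measures~\cite{Loe} with point masses $N^{-d}$ and $N^{2-s}$ respectively. On an internal set of finite measure, a bounded measurable function agrees almost everywhere with the standard part of a bounded internal function. Also, a null subset lies in internal sets of arbitrarily small measure.

The standard part $\iota$ of $\iota_N$ gives measure preserving maps $G^d\to\A^d$ and, by~\eqref{eq-HL}, $\Omega\to X$. Invertible rational linear maps (preserving the set $Q=0$, in the case of $\Omega$) commute with $\iota$ and preserve all these measures. In particular we may clear bounded denominators by rescaling.

All functions on $G^d$ and $\Omega$ below are bounded and measurable. The conditional expectation of $f$ with respect to $\iota$ is a function $\widetilde f$ on $\A^d$ or $X$. We call $f$ \emph{local} if $f=\widetilde f\circ\iota$ almost everywhere, and \emph{balanced} if $\widetilde f=0$. Every function is a sum of a local and a balanced one. The product of a local and a balanced function is balanced. Our goal is the following identity on $\Omega$, for functions $f_i$ on $G$:
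\begin{equation}\label{eq-goal}
\Big(\prod_{i=1}^sf_i(x_i)\Big)^{\sim}=\prod_{i=1}^s\widetilde f_i(\xi_i).
\end{equation}

\subsection{Projections with three free variables}
The estimates here are proved for large standard $N$ and then transferred. For $\alpha\in\R/\Z$ put
\[
H(\alpha)=\min_{q\ge1}\max(q,N^2\|q\alpha\|),\qquad\M_K=\{\alpha:K\le H(\alpha)<2K\}.
\]
The set $\M_K$ has measure $O(K^2/N^2)$. The number $H(\alpha)$ is the least supremum norm of a non-zero vector in the lattice $\{(h,N^2(\alpha h-a)):h,a\in\Z\}$, which has determinant $N^2$. Hence $H(\alpha)\le N$, and any square of side $N$ contains $O(N/H(\alpha))$ lattice points. This proves the case $k=1$ of
\begin{equation}\label{eq-weyl}
\sum_{h\in\Z^k,\ |h|\ll N}(1+N\|\alpha Ah\|)^{-2k}\ll(N/H(\alpha))^k,
\end{equation}
where $A$ is a fixed injective integer matrix. The general case follows by selecting $k$ independent rows of $A$. We combine~\eqref{eq-weyl} with the bound $\sum_{x\in\Z^n}\psi(x/N)e(\beta\cdot x)\ll N^n(1+N\|\beta\|)^{-2k}$ for smooth compactly supported $\psi$.

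The next lemma is a restriction estimate of the kind introduced by Bourgain~\cite{Bou}.

\begin{lemma}\label{lem-mean}
Let $Q_1$ be a nondegenerate integral binary quadratic form, and let $S(\alpha)=\sum_{y\in\Z^2,\,|y|\ll N}F(y)e(\alpha Q_1(y))$ with $|F|\le1$. Then $\int_{\M_K}|S|^2\ll N^2K^{1/4}$ for all $K\ge1$.
\end{lemma}

\begin{proof}
Let $\theta(\alpha)=\sum_y\psi(y/N)e(\alpha Q_1(y))$, where $\psi\ge0$ is a smooth cutoff with $\psi(y/N)\ge1$ on the range of summation in $S$. Squaring and using~\eqref{eq-weyl} gives $\theta\ll N^2/H$. By orthogonality, $\int_0^1|S|^2\le\int_0^1|\theta|^2\ll N^2\log N$. So we may assume that $K\le N^{1/3}$. By duality and Schur's test, it is enough to prove that
\[
\int_{\M_K}\frac{N^2\,d\beta}{H(\alpha-\beta)}\ll K^{1/4}\qquad\text{for }\alpha\in\M_K.
\]

Put $\langle\eta\rangle=\max(1,|\eta|)$. Write $\alpha=a/q+\eta/N^2$ and $\beta=a'/q'+\eta'/N^2$, with reduced fractions, so that $H(\alpha)=q\langle\eta\rangle$ and $H(\beta)=q'\langle\eta'\rangle$. Let $q''$ be the denominator of $a/q-a'/q'$. Then $q''\langle\eta-\eta'\rangle\le8K^2<N/2$. A primitive lattice vector this short is a shortest one, so $H(\alpha-\beta)=q''\langle\eta-\eta'\rangle$. Since $H(\beta)\le2H(\alpha)$, the integral is at most
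\[
2\sum_{a'/q',\ q'<2K}\frac{q}{q'q''}\int_\R\frac{\langle\eta\rangle\,d\eta'}{\langle\eta'\rangle\langle\eta-\eta'\rangle}.
\]
The last integral is $O(\log 4K)$. The sum is bounded by the product, over $p<2K$, of the corresponding sums over $\Q_p/\Z_p$. If $p\nmid q$, the factor is $1+1/p$. If $p^k$ exactly divides $q$, then $p^k$ divides $q'$ or $q''$. So the terms with $p^{k+1}\nmid q'$ contribute at most $2(k+1)$, and the others contribute at most $\sum_{j>k}p^{k-j}\le1$. The total is $O(\tau(q)^3\log^24K)=O(K^{1/4})$, where $\tau$ is the divisor function.
\end{proof}

\begin{lemma}\label{lem-proj}
Let $\pi:\Q^s\to\Q^d$ be a linear surjection with kernel $W$. Suppose that $\dim W\ge3$ and that $W^\perp$ contains a nondegenerate plane. Then $\pi:\Omega\to G^d$ pulls null sets back to null sets, and balanced functions back to balanced functions.
\end{lemma}

\begin{proof}
By Fubini's theorem we may replace $W$ by a three-dimensional subspace. Splitting off the plane, we obtain rational coordinates $(y,z,u)\in\Q^2\times\Q^{s-5}\times\Q^3$ with $\pi(x)=(y,z)$ and $Q=Q_1(y)+Q_2(z,u)$, where $Q_1$ and $Q_2$ are nondegenerate. We may take them to be integral.

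Let $F$ be internal, with $|F|\le1$, supported on integer points of size $O(N)$. For $\psi\in C_c^\infty(\R^3)$ and $\gamma\in\Q^3$, put
\[
\Sigma=\sum_{(y,z,u)\in{}^*\Z^s,\ Q=0}F(y,z)\psi(u/N)e(\gamma\cdot u).
\]
We shall show that for every standard $K_0\ge1$,
\begin{equation}\label{eq-proj}
\st\big(N^{2-s}|\Sigma|\big)\ll K_0^2\|\widetilde F\|_{L^1}+K_0^{-3/8}.
\end{equation}
After rescaling, both assertions follow. For the first, take $F$ to be the indicator of an internal set of small measure. For the second, absorb a test function of $(y,z)$ into $F$ and let $K_0\to\infty$; the resulting test functions span a dense subspace.

We have $\Sigma=\sum_z\int_0^1S_zT_z$, where
\[
S_z(\alpha)=\sum_yF(y,z)e(\alpha Q_1(y)),\qquad T_z(\alpha)=\sum_u\psi(u/N)e(\alpha Q_2(z,u)+\gamma\cdot u).
\]
In $\sum_{|z|\ll N}|T_z|^2$, insert a smooth cutoff in $z$ and expand the square, with $h$ the difference of the two values of $u$. The phase is linear in $(z,u)$. Its frequency is $\alpha Ah$ with $A$ injective, because $Q_2$ is nondegenerate. So~\eqref{eq-weyl} gives $\sum_z|T_z|^2\ll N^{s+1}H^{-3}$. By Lemma~\ref{lem-mean} and the Cauchy--Schwarz inequality,
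\[
\sum_z\int_{\M_K}|S_zT_z|\ll(N^{s-3}K^{1/4})^{1/2}(N^{s-1}K^{-1})^{1/2}=N^{s-2}K^{-3/8}.
\]
We sum this over $K=K_0,2K_0,4K_0,\dots$.

The remaining $\alpha$ have $H(\alpha)<K_0$ and form a set of measure $O(K_0^2/N^2)$. For each of them, $e(\alpha Q(x))$ is infinitely close to a continuous function of $\iota(x)$ on the integer points in question. Hence $\st|N^{-s}\sum_zS_zT_z|\ll\|\widetilde F\|_{L^1}$. This proves~\eqref{eq-proj}.
\end{proof}

Every linear form is $B(w,\cdot)$ for a unique \emph{dual vector} $w$. Every non-zero vector lies in a nondegenerate plane. So every non-zero rational linear form $\Omega\to G$ pulls null sets back to null sets, which proves the first assertion of Theorem~\ref{thm-count}.

\begin{corollary}\label{cor-pair}
Let $\ell,\ell'$ be independent rational linear forms. Suppose that $s\ge6$, or that their dual vectors span a nondegenerate plane. If $f$ is balanced on $G$ and $f'$ is arbitrary, then $f(\ell(x))f'(\ell'(x))$ is balanced on $\Omega$.
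\end{corollary}

\begin{proof}
In both cases the dual vectors lie in a subspace of dimension at most $s-3$ that contains a nondegenerate plane. Apply Lemma~\ref{lem-proj} with this subspace as $W^\perp$.
\end{proof}

\subsection{Reflections}
For $v\in\Q^s$ with $Q(v)\ne0$, the reflection
\[
\sigma_vx=x-\frac{B(x,v)}{Q(v)}\,v
\]
preserves $Q$ and depends only on the line $[v]$. Let $\Pi\subset\Q^s$ be a plane on which $Q$ does not vanish identically. Let $\mathcal L$ be the set of lines $[v]\subset\Pi$ with $Q(v)\ne0$.

\begin{lemma}\label{lem-returns}
For almost every $\xi\in X$, some compact set contains $\sigma_v\xi$ for infinitely many $[v]\in\mathcal L$.
\end{lemma}

\begin{proof}
By rescaling, we may restrict to those $\xi$ whose finite part $\xi_f$ lies in $\Zh^s$. Choose a basis $b_1,b_2\in\Z^s$ of $\Pi$ in which $Q$ is a multiple of $Q_0$, where $Q_0$ is the norm form of the ring of integers of a quadratic field, or $v_1^2$, or $v_1v_2$. Put $\lambda=(B(\xi_f,b_1),B(\xi_f,b_2))\in\Zh^2$. It is enough to find infinitely many non-proportional $v\in\Z^2$ with
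\begin{equation}\label{eq-return}
0<|v|^2\ll|Q_0(v)|\qquad\text{and}\qquad Q_0(v)\mid\lambda_1v_1+\lambda_2v_2.
\end{equation}

We first show that the law of $\lambda$ is absolutely continuous with respect to Haar measure. This holds at each single prime, since $(Q,\lambda)$ is a submersion outside $\Pi$. Now let $p$ be large. The zeros that lie in $\Pi$ modulo $p$ have $\mu_p$-measure $O(p^{2-s})$. Every other residue class of zeros has measure $p^{1-s}$, and $\lambda$ maps it uniformly onto a residue class.

The number of zeros modulo $p$ with a given value $\lambda\ne0$ is $p^{s-3}(1+O(1/p))$. Indeed, if $\Pi$ is nondegenerate, we are counting representations of a constant by a nondegenerate form in $s-2\ge3$ variables. Otherwise, in suitable coordinates, $Q=cy_1^2+y_2y_3+Q'$ and $\lambda=(2cy_1,y_3)$, where $Q'$ is nondegenerate in $s-3\ge2$ variables. The equation is then linear in $y_2$, or asks $Q'$ to represent a non-zero constant. For $\lambda=0$ the count is $O(p^{s-3})$.

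Thus, apart from a measure of mass $O(p^{-2})$, the $p$-component of $\lambda$ has density $1+O(1/p)$ on $\Z_p^2\setminus p\Z_p^2$. Its squared Hellinger distance from Haar measure is $O(p^{-2})$. These quantities are summable, so Kakutani's theorem~\cite{Kak} gives absolute continuity. We may therefore take $\lambda$ to be Haar random.

\smallskip

\noindent\emph{Case 1. $Q_0$ is a norm form.} For a set of primes $p$ of positive density there is $v$ with $Q_0(v)=\pm p$. Multiplying by a unit, we can arrange that $|v|^2\ll p$. The events $p\mid\lambda_1v_1+\lambda_2v_2$ are independent and have probability $1/p$. By the Borel--Cantelli lemma, infinitely many of them occur almost surely.

\smallskip

\noindent\emph{Case 2. $Q_0=v_1^2$.} Almost surely, infinitely many primes $p$ divide $\lambda_2$ exactly once and do not divide $\lambda_1$. For each of them, some $v=(p,j)$ with $0<j<p$ satisfies~\eqref{eq-return}.

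\smallskip

\noindent\emph{Case 3. $Q_0=v_1v_2$.} We argue as in Erd\H{o}s's multiplication table problem~\cite{Erd}. Let $A_i$ be the largest divisor of $\lambda_i$ composed of primes at most $Y$. By Mertens's estimate, a given pair $(A_1,A_2)$ has probability $O(1/(A_1A_2\log^2Y))$. Group the possible pairs into classes according to $n=A_1A_2$ and $\lfloor\log_2A_1\rfloor$.

Suppose that $(A_1',A_2')$ is in the class of $(A_1,A_2)$, and write $A_1'/A_1=v_1/v_2$ in lowest terms. Then $v_2\mid A_1$, $v_1\mid A_2$ and $1/2<v_1/v_2<2$, so $v$ satisfies~\eqref{eq-return}. The number of classes with a given $n$ is at most
\[
\min(\tau(n),1+\log_2n)\ll\tau(n)^{1/2}(\log Y)^{1/2}n^{1/\log Y}.
\]
Hence the probability that the class of $(A_1,A_2)$ has at most $k$ members is
\[
\ll\frac{k}{(\log Y)^{3/2}}\prod_{p\le Y}\sum_{j\ge0}\frac{\sqrt{j+1}}{p^{j(1-1/\log Y)}}\ll k(\log Y)^{\sqrt2-3/2}.
\]
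As $\sqrt2<3/2$, this tends to zero as $Y\to\infty$, for each $k$.
\end{proof}

We can now prove the orthogonality criterion.

\begin{lemma}\label{lem-criterion}
Let $f,h$ be functions on $\Omega$, with $h\circ\sigma_v=h$ for all $[v]\in\mathcal L$. Suppose there is $C$ such that, for each $[v]\in\mathcal L$, the function $(f\circ\sigma_v)\overline{(f\circ\sigma_{v'})}$ is balanced for all but at most $C$ lines $[v']\in\mathcal L$. Then $fh$ is balanced.
\end{lemma}

\begin{proof}
Assume that $|f|,|h|\le1$. Put $g=(fh)^\sim$ and $g_v=g\circ\sigma_v=((f\circ\sigma_v)h)^\sim$. For a finite set of lines put $\Sigma=\sum_v|g_v|^2$. Then $\Sigma$ is the conditional expectation of $h\sum_v\overline{(g_v\circ\iota)}(f\circ\sigma_v)$. The conditional Cauchy--Schwarz inequality gives
\[
\Sigma^2\le\sum_{v,v'}|g_v||g_{v'}|\,\Big|\big((f\circ\sigma_v)\overline{(f\circ\sigma_{v'})}\big)^{\sim}\Big|\le C\Sigma.
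\]
So $\sum_{[v]\in\mathcal L}|g\circ\sigma_v|^2\le C$ almost everywhere. Integrating over a compact set $Z$, and using that $\sigma_v$ is a measure preserving involution, we get
\[
\int_X|g(\xi)|^2\,\#\{[v]\in\mathcal L:\sigma_v\xi\in Z\}\,d\mu(\xi)\le C\mu(Z).
\]
Letting $Z$ exhaust $X$, Lemma~\ref{lem-returns} forces $g=0$ almost everywhere.
\end{proof}

\begin{lemma}\label{lem-one}
Let $E\subseteq\Q^s$ be a subspace, and let $\ell$ be a rational linear form with $\ell|_E\ne0$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $Q$ does not vanish identically on $E\cap\ker\ell$;
\item[(b)] $s\ge6$, $\dim E\ge3$, and $Q$ does not vanish identically on $E$.
\end{enumerate}
If $f$ is balanced on $G$, and $h(x)$ depends only on linear forms that vanish on $E$, then $f(\ell(x))h(x)$ is balanced on $\Omega$.
\end{lemma}

\begin{proof}
Let $w$ be the dual vector of $\ell$. We shall choose a plane $\Pi\subseteq E$ on which neither $Q$ nor $\ell$ vanishes identically. Then $h\circ\sigma_v=h$ for $[v]\in\mathcal L$. The dual vector of $\ell\circ\sigma_v$ is $w+u_v$, where $u_v=-\ell(v)v/Q(v)$. Distinct lines give distinct $u_v$. By Lemma~\ref{lem-criterion}, it suffices to check that Corollary~\ref{cor-pair} applies to $\ell\circ\sigma_v$ and $\ell\circ\sigma_{v'}$, with boundedly many exceptions $[v']$ for each $[v]$.

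In case (b), we can also require that $w\notin\Pi$. The vectors $w+u_v$ are then pairwise independent, as needed.

In case (a), let $\Pi$ contain a vector $a$ with $\ell(a)=0\ne Q(a)$. Then $\ell$ does not divide $Q$ on $\Pi$, so the conic $Q(u)+\ell(u)=0$ in $\Pi$ is absolutely irreducible and smooth. It contains every $u_v$. The Gram determinant of $w+u_v$ and $w+u_{v'}$ is $\delta(4Q(w)-\delta)$, where
\[
\delta=Q(u_{v'}-u_v)=Q(u_v)-\ell(u_{v'})-B(u_v,u_{v'}).
\]
By smoothness at $u_v$, the right side is a non-constant affine function of $u_{v'}$. So it takes each value at most twice on the conic, and the determinant vanishes for at most four lines $[v']$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-count}}
We must prove~\eqref{eq-goal}. One family of forms needs a separate argument. Suppose that, after reordering the variables,
\begin{equation}\label{eq-matching}
Q=a_1x_1x_2+a_2x_3x_4+\dots+a_{s/2}x_{s-1}x_s,\qquad s\ge6.
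\end{equation}
Rescale, and absorb product test functions into the $f_i$. It is then enough to show that $\int_0^1\prod_kS_k=o(N^{s-2})$ when some $f_i$ is balanced, where $S_k(\alpha)=\sum_{|x|,|y|\ll N}f_{2k-1}(x)f_{2k}(y)e(\alpha a_kxy)$. The Cauchy--Schwarz inequality in $x$ and~\eqref{eq-weyl} give $S_3\ll N^2H^{-1/2}$. Applying Lemma~\ref{lem-mean} to $S_1$ and $S_2$, we see that $\M_K$ contributes $O(N^{s-2}K^{-1/4})$. For bounded $K$ the integrand is $o(N^s)$, as in the proof of Lemma~\ref{lem-proj}. This settles~\eqref{eq-matching}.

For the other forms we use the plane $\Pi=\langle\be_1,\be_2\rangle$. Let
\[
W=\{x\in\Q^s:x_1=x_2=\partial_1Q(x)=\partial_2Q(x)=0\},
\]
and let $d$ be its codimension. Note that $\Pi\subseteq W^\perp$ and $\Pi\cap W=0$. If $s=5$, genericity lets us order the variables so that $Q|_\Pi\ne0$, $d=4$ and $Q|_W\ne0$.

\begin{claim}\label{cl-pair}
Let $s\ge6$, and let $Q$ be neither diagonal nor of the shape~\eqref{eq-matching}. The variables can be ordered so that $Q|_\Pi\ne0$, $d\ge3$, $\partial_1Q$ is not a multiple of $x_2$, and $\partial_2Q$ is not a multiple of $x_1$.
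\end{claim}

\begin{proof}
Join $i\ne k$ by an edge if $x_ix_k$ occurs in $Q$. The condition $d\ge3$ says that some edge leaves the chosen pair of indices. Suppose first that some $x_i^2$ occurs. If an edge $jk$ avoids $i$, choose the pair $\{i,j\}$. Otherwise take an edge $ik$, and choose $\{i,j\}$ with $j\notin\{i,k\}$ and $\partial_jQ$ not a multiple of $x_i$. By nondegeneracy, the last condition excludes at most one $j$.

If no square occurs, choose an edge whose ends both have degree at least two. If there is none, the graph is a union of stars, and nondegeneracy makes it a perfect matching. This is~\eqref{eq-matching}.
\end{proof}

\begin{claim}\label{cl-two}
If $h$ is a function on $\Omega$ depending only on $x_3,\dots,x_s$, then
\begin{equation}\label{eq-two}
(f_1(x_1)f_2(x_2)h)^\sim=\widetilde f_1(\xi_1)\widetilde f_2(\xi_2)\,\widetilde h.
\end{equation}
\end{claim}

\begin{proof}
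Put $f=f_1(x_1)f_2(x_2)$. For distinct $[v],[v']\in\mathcal L$, let $L_1,L_2$ be the first two coordinates of $\sigma_vx$, and let $L_3,L_4$ be those of $\sigma_{v'}x$. Thus
\begin{equation}\label{eq-four}
(f\circ\sigma_v)\overline{(f\circ\sigma_{v'})}=f_1(L_1)f_2(L_2)\overline{f_1(L_3)f_2(L_4)}.
\end{equation}
Since $v,v'$ form a basis of $\Pi$, the forms $L_1-L_3$ and $L_2-L_4$ form a basis of $\langle\partial_1Q,\partial_2Q\rangle$. It follows that the common kernel of $L_1,\dots,L_4$ is $W$.

\smallskip

\noindent\emph{Case 1. $d=4$.} By symmetry and Lemma~\ref{lem-criterion}, it suffices to show that~\eqref{eq-four} is balanced when $f_1$ is. Apply Lemma~\ref{lem-one} with $\ell=L_1$ and with $E$ the common kernel of $L_2,L_3,L_4$. If $s=5$, then (a) holds, as $E\cap\ker L_1=W$. If $s\ge6$, then (b) holds. Indeed, $\dim E\ge3$, and $Q|_E=0$ would place $E$ in the four-dimensional space $W^\perp$. Then $E\cap\Pi\ne0$, whereas $L_3$ and $L_4$ are independent on $\Pi$.

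\smallskip

\noindent\emph{Case 2. $d=3$.} Here $s\ge6$. The radical $W\cap W^\perp$ of the three-dimensional space $W^\perp$ meets $\Pi$ trivially, so it has dimension at most one. Therefore Lemma~\ref{lem-proj} applies to $W$.

Let $w_1,w_2$ be the dual vectors of $x_1,x_2$. Neither is an isotropic vector of $\Pi$. Indeed, the first coordinate of $w_1$ is $2Q(w_1)$, so otherwise $w_1$ would be a multiple of $\be_2$, contrary to Claim~\ref{cl-pair}; the same goes for $w_2$. The vectors $\sigma_{v'}w_i$ are distinct, lie in $w_i+\Pi$, and have the same value of $Q$. So each line through the origin contains at most two of them. Hence, for each $[v]$, the forms $L_1,\dots,L_4$ are pairwise non-proportional for all but boundedly many $[v']$. For such $[v']$ they satisfy a single relation $\sum_jc_jL_j=0$, with integers $c_j$ of which at most one is zero.

After rescaling, we may assume that $f_1,f_2$ are supported on $J={}^*\Z\cap[-DN,DN]$ for a standard $D$. A \emph{character} is the standard part of a function $e(\theta n)$ on $J$, with $\theta\in{}^*\R$. A character is local if $\|q\theta\|=O(1/N)$ for some standard $q\ge1$, and is balanced otherwise. Call a function on $J$ \emph{uniform} if it is orthogonal to all characters; it is then balanced. Conditioning on the $\sigma$-algebra generated by the characters, as in~\cite{Sze}, writes each $f_i$ as a uniform function plus a bounded almost everywhere limit of linear combinations of characters. The identity~\eqref{eq-two} is bilinear and is preserved under such limits. So there are two situations to consider.

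Suppose that $f_1$ or $f_2$ is uniform. Regard~\eqref{eq-four} as a function $F$ on $G^3$. Then $\widetilde F$ has compact support. Each of its Fourier coefficients is the standard part of
\[
N^{-3}\sum_{\sum c_jn_j=0}\ \prod_{j=1}^4g_j(n_j)=N^{-3}\int_0^1\prod_{j=1}^4\Big(\sum_ng_j(n)e(c_j\alpha n)\Big)d\alpha,
\]
where the $g_j$ are internal representatives of $f_1,f_2,\overline{f_1},\overline{f_2}$ multiplied by characters. One factor of the integrand is $o(N)$ uniformly in $\alpha$. Two of the other three have $c_j\ne0$, and we apply Parseval's identity to them. The last is $O(N)$. Thus $\widetilde F=0$. By Lemmas~\ref{lem-proj} and~\ref{lem-criterion}, $fh$ is balanced, so both sides of~\eqref{eq-two} vanish.

Suppose finally that $f_i(n)=e(\theta_in)$ on $J$ for $i=1,2$. If both are local, \eqref{eq-two} is trivial. Otherwise one is balanced, and~\eqref{eq-four} is a local function times
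\[
e(\theta_1(L_1-L_3))\,e(\theta_2(L_2-L_4)),
\]
where the two characters are now taken on $J-J$. This is balanced by Corollary~\ref{cor-pair}. By Lemma~\ref{lem-criterion}, both sides of~\eqref{eq-two} vanish again.
\end{proof}

It remains to find $\widetilde h$ for $h=\prod_{i\ge3}f_i(x_i)$. Choose $a\in\Pi$ with $Q(a)\ne0$. If $f_i$ is balanced for some $i\ge3$, then $h$ is balanced, by Lemma~\ref{lem-one}(a) with $E=\langle a,\be_i\rangle$ and $\ell=x_i$. Splitting each $f_i$ into its local and balanced parts gives $\widetilde h=\prod_{i\ge3}\widetilde f_i(\xi_i)$. With Claim~\ref{cl-two}, this proves~\eqref{eq-goal} and Theorem~\ref{thm-count}.\qed

\section{Characterisation of Ramsey forms}\label{sec-char}

\subsection{Fractional colourings}
In this subsection $Q$ is as in Theorem~\ref{thm-count}. Weak convergence means weak-$*$ convergence in $L^\infty(\A)$.

\begin{lemma}\label{lem-weak}
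For $\phi\in C_c(\A^s)$, the integral $\int_X\phi(\xi)\prod_iu_i(\xi_i)\,d\mu$ is a weakly continuous function of $(u_1,\dots,u_s)$ on the set where all $|u_i|\le1$.
\end{lemma}

\begin{proof}
This set is metrisable, so consider sequences $u_{i,j}\to u_i$. By the first assertion of Theorem~\ref{thm-count} and bounded convergence, we may assume that each $u_{i,j}$ is continuous. Put $f_{i,j}=u_{i,j}\circ\iota_{N_j}$. If $N_j$ grows fast enough, then $f_{i,j}\rightharpoonup u_i$, and by~\eqref{eq-HL} the normalised sum in Theorem~\ref{thm-count} is within $1/j$ of $\int_X\phi\prod_iu_{i,j}\,d\mu$. Now apply that theorem.
\end{proof}

A \emph{fractional $r$-colouring} of a set $Z\subseteq\A$ is a tuple $\Phi=(\Phi_1,\dots,\Phi_r)$ of non-negative functions in $L^\infty(\A)$ whose sum is the indicator of $Z$. Put
\[
\Lambda(\Phi)=\sum_{c=1}^r\int_X\prod_{i=1}^s\Phi_c(\xi_i)\,d\mu(\xi).
\]
Given $r$-colourings of $[N_j]$ with $N_j\to\infty$, the indicators of the colour classes converge along a subsequence to a fractional colouring $\Phi$ of $(0,1]\times\Zh$. By Theorem~\ref{thm-count}, along this subsequence
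\begin{equation}\label{eq-limit}
\#\{\text{monochromatic solutions}\}=(\Lambda(\Phi)+o(1))N_j^{s-2}.
\end{equation}

\begin{lemma}\label{lem-positive}
Suppose that $Q$ has a monic zero over $\Q_p$ for all $p\le\infty$. Then $\Lambda(\Phi)>0$ for every fractional $r$-colouring $\Phi$ of $(0,1]\times\Zh$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the set of fractional $r$-colourings $\Phi$ of $\R_{>0}\times\A_f$ with $\Lambda(\Phi)=0$. It is weakly compact by Lemma~\ref{lem-weak}. The group $\mathbb I=\R_{>0}\times\A_f^\times$ acts on it by dilations, since a dilation multiplies $\mu$ by a constant.

Suppose that the lemma fails. Dilating a counterexample gives fractional colourings of $(0,n]\times(n!)^{-1}\Zh$ with $\Lambda=0$, and a weak limit of these lies in $\mathcal F$. So $\mathcal F$ is non-empty. As $\mathbb I$ is abelian, the Markov--Kakutani theorem gives an $\mathbb I$-invariant probability measure $\mathbb P$ on $\mathcal F$.

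For a large integer $m$, put
\[
U=[1,2^{1/m})\times\prod_{p\le m}(1+p^m\Z_p)\times\prod_{p>m}\Z_p.
\]
A \emph{cell} is a set $V=aU$ with $a\in\mathbb I$. Let $\Phi_c(V)$ be the mean of $\Phi_c$ on $V$, and let $\osc_V\Phi$ be the mean of $\sum_c|\Phi_c-\Phi_c(V)|$ on $V$. The latter is lower semicontinuous in $\Phi$. By invariance, $\varepsilon_m=\int\osc_V\Phi\,d\mathbb P$ does not depend on $V$.

Up to a null set, $[1,2)\times\Zh$ is tiled by countably many cells, and their diameters tend to zero uniformly as $m\to\infty$. Approximating a fixed $\Phi$ in $L^1$ by continuous functions shows that the average of $\osc_V\Phi$ over this tiling, weighted by measure, tends to zero. By bounded convergence, $\varepsilon_m\to0$.

\begin{claim}\label{cl-cells}
There are numbers $\delta_m\to0$ and, for each $m$, elements $b_1,\dots,b_s\in\mathbb I$ such that for all $\Phi\in\mathcal F$, $c\in[r]$, $a\in\mathbb I$ and $d\in\N$, the cells $V_i=ab_i^dU$ satisfy
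\[
\prod_{i=1}^s\Phi_c(V_i)\le\sum_{i=1}^s\osc_{V_i}\Phi+\delta_m.
\]
\end{claim}

\begin{proof}
Let $p\le m$ or $p=\infty$, and take a monic zero $x(t)$ over $\Q_p$ with exponents $k_{i,p}$. We may assume that the least exponent is zero. Then $x(0)\ne0$, so some partial derivative of $Q$ is non-zero at $x(0)$. Truncate the series after degree $k=\max_ik_{i,p}$, and correct one coordinate by $O(t^{k+1})$ using the implicit function theorem. For every small $t\ne0$, this gives a zero in $\Q_p^s$ with coordinates $t^{k_{i,p}}(1+O(t))$.

Choose $t_p\ne0$, with $t_\infty>0$, so small that for $|t|_p\le|t_p|_p$ these factors $1+O(t)$ lie in $1+p^m\Z_p$, or differ from $1$ by less than $m^{-2}$ if $p=\infty$. Let $b_i$ have components $t_p^{k_{i,p}}$ at these places and $1$ at the others.

By invariance of $\mathcal F$ we may take $a=1$. We construct a probability measure $\nu=\prod_p\nu_p$, absolutely continuous with respect to $\mu$, whose $i$th marginal is close to uniform on $V_i$.

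For $p\le m$, let $\nu_p$ be the normalised restriction of $\mu_p$ to $\prod_it_p^{dk_{i,p}}(1+p^m\Z_p)$. This open set contains a non-singular zero, so it has positive measure. The measure $\nu_p$ is invariant under multiplication by $1+p^m\Z_p$, so its marginals are uniform.

For $p>m$, let $\nu_p$ be the normalised restriction of $\mu_p$ to $\Z_p^s$. If we made this choice at all primes, each marginal would be a product measure on $\Zh$, absolutely continuous by Theorem~\ref{thm-count}. By martingale convergence, its factor over the primes $p>m$ is within $o(1)$ of Haar measure in total variation as $m\to\infty$.

For $p=\infty$, choose $x$ according to $\mu_\infty$ among the zeros with $|x_it_\infty^{-dk_{i,\infty}}-1|<m^{-2}$ for all $i$. Choose $\rho$ independently and uniformly in $[1,2^{1/m})$, and let $\nu_\infty$ be the law of $\rho x$. Its marginals are within $O(1/m)$ of the required uniform measures.

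Altogether, the $i$th marginal of $\nu$ is within $o(1)$ of uniform on $V_i$, uniformly in $d$. Since $\int\prod_i\Phi_c(\xi_i)\,d\nu=0$, the claim follows on replacing each $\Phi_c(\xi_i)$ by $\Phi_c(V_i)$.
\end{proof}

By Gallai's theorem (see~\cite{GRS}), there is $M=M(r,s)$ such that every $r$-colouring of $[M]^s$ contains a monochromatic set $\{n+d\be_1,\dots,n+d\be_s\}$ with $d\ge1$. Write $b^n=\prod_ib_i^{n_i}$. Given $\Phi\in\mathcal F$, colour $n\in[M]^s$ by some $c$ with $\Phi_c(b^nU)\ge1/r$. Gallai's theorem and Claim~\ref{cl-cells} give
\[
r^{-s}\le\sum_{n\in[M]^s}\osc_{b^nU}\Phi+\delta_m.
\]
Integrating over $\Phi$ gives $r^{-s}\le M^s\varepsilon_m+\delta_m$. As $M$ does not depend on $m$, this is false for large $m$.
\end{proof}

\subsection{Monic zeros from monochromatic solutions}

\begin{lemma}\label{lem-necessary}
If $s\ge3$ and $Q=0$ is Ramsey, then $Q$ has a monic zero over $\Q_p$ for every $p\le\infty$.
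\end{lemma}

\begin{proof}
Let $V$ be the part of the projective quadric $Q=0$ on which no coordinate vanishes. It is smooth. By Hironaka's theorem~\cite{Hir}, it is the complement of a simple normal crossings divisor in a smooth projective variety $\overline V$ over $\Q$.

Fix $p$. Given $\varepsilon>0$ and finitely many continuous unitary characters $\chi$ of $\Q_p^\times$, colour $n\in\N$ by the approximate values of $\chi(n)$. A monochromatic solution gives $x\in V(\Q)$ with $|\chi(x_i/x_1)-1|<\varepsilon$ for all these $\chi$ and all $i$. We obtain a net of points along which $\chi(x_i/x_1)\to1$ for every $\chi$ and $i$. By compactness, we may assume that it converges to a point of $\overline V(\Q_p)$.

At this point there are analytic coordinates $z$ in which the boundary is $z_1\cdots z_l=0$, where possibly $l=0$. In these coordinates,
\[
x_i/x_1=u_i(z)z^{m_i},\qquad u_i(0)\ne0,\qquad m_i\in\Z^l,
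\]
with $u_i$ analytic and $z^{m_i}$ a Laurent monomial in $z_1,\dots,z_l$. Let
\[
\Gamma=\{(\zeta^{m_1},\dots,\zeta^{m_s}):\zeta\in(\Q_p^\times)^l\}\le(\Q_p^\times)^s.
\]
This subgroup is closed, by the Smith normal form and because the $n$th powers are closed in $\Q_p^\times$ for each $n$. A character of $(\Q_p^\times)^s$ that is trivial on $\Gamma$ takes the same value at $(x_i/x_1)_i$ and at $(u_i(z))_i$. Passing to the limit, it equals $1$ at $(u_i(0))_i$. By Pontryagin duality, $(u_i(0))_i\in\Gamma$.

Choose $\zeta$ with $u_i(0)\zeta^{m_i}=1$ for all $i$, and substitute $z=(\zeta_1t,\dots,\zeta_lt,0,\dots,0)$. Each $x_i/x_1$ becomes a Laurent series in $t$ with lowest coefficient $1$. Multiplying by a power of $t$ gives a monic zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-char}}
Clearly (iii) implies (i), and (i) implies (ii) by Lemma~\ref{lem-necessary}. Assume (ii). Then $Q(\one_I)=0$ for some non-empty $I$, so $Q$ is indefinite. Prendiville~\cite{Pre} proved (iii) for every diagonal form in at least five variables that satisfies Rado's condition. If $Q$ is not diagonal and (iii) fails, then~\eqref{eq-limit} gives a fractional colouring of $(0,1]\times\Zh$ with $\Lambda(\Phi)=0$. This contradicts Lemma~\ref{lem-positive}.\qed

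\subsection{Proof of Theorem~\ref{thm-optimal}}
We may assume that $Q$ is indefinite. Let $c=\liminf M_r(N)/N^{s-2}$. By~\eqref{eq-limit}, $c=\Lambda(\Phi)$ for some fractional colouring $\Phi$ of $(0,1]\times\Zh$.

A \emph{step colouring} of order $m$ gives a single colour to each set $(\frac{j-1}m,\frac jm]\times(a+m\Zh)$. Every fractional colouring of $(0,1]\times\Zh$ is a weak limit of step colourings. To see this, approximate it by one that is constant and rational on such sets, and subdivide each interval in the prescribed proportions. By Lemma~\ref{lem-weak}, some step colouring $\Psi$ has $\Lambda(\Psi)<c+\varepsilon/2$.

Pulling $\Psi$ back by $\iota_N$ gives a colouring of $[N]$ of the required kind. By~\eqref{eq-limit}, it has $(\Lambda(\Psi)+o(1))N^{s-2}$ monochromatic solutions as $N\to\infty$. As $\varepsilon$ is arbitrary, both assertions follow.\qed

\section{Concluding remarks}\label{sec-remarks}

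\subsection{Deciding the Ramsey property}
Although condition (ii) involves all primes and unbounded exponents, it can be checked in finite time.

\begin{corollary}
There is an algorithm that decides, for a form as in Theorem~\ref{thm-char}, whether $Q=0$ is Ramsey.
\end{corollary}

\begin{proof}
In Lemma~\ref{lem-necessary}, the entries of $m_i$ are the orders of $x_i/x_1$ along boundary components of $\overline V$. Resolution of singularities is effective~\cite{BM}. So in (ii) we may restrict the exponents $(k_i)$, normalised to have minimum zero, to a finite computable list that does not depend on $p$. By Hensel's lemma, a monic zero with given exponents exists if one exists modulo $t^{1+\max k_i}$. Thus (ii) says that one explicit first-order sentence holds in $\R$ and in every $\Q_p$. This is decidable by the theorems of Tarski and Ax~\cite{Ax}.
\end{proof}

\subsection{Further directions}
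We have not treated the forms in five variables that are neither generic nor diagonal. The main difficulty is Case~2 of Claim~\ref{cl-two}, where only two free variables would remain. We expect Theorem~\ref{thm-char} to hold for these forms as well.

With four variables, a family of reflections removes two functions and doubles the other two, so our iteration makes no progress. It would be very interesting to know whether monic zeros also characterise the Ramsey forms in three and four variables.

\end{document}
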